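\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,mathtools}
\usepackage[unicode]{hyperref}
\allowdisplaybreaks
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

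\begin{document}

\title[Strong Subconvexity for Twisted $\GL_n$ $L$-Functions]{Strong Subconvexity for Twisted $\GL_n$ $L$-Functions to Factorable Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove subconvex bounds in the conductor aspect for $L$-functions of every degree $n$, with a power saving that does not deteriorate as $n$ grows. For a cusp form of level one on $\GL_n$ twisted by a primitive character whose conductor $q$ is squarefree and has a divisor of size $q^{1/3}$, we obtain $q^{n/4 - 1/12 + \e}$. No selfduality or Ramanujan hypothesis is needed. The same bound holds for all tamely ramified cusp forms of conductor $q^n$ with a given archimedean component, and the saving becomes $q^{m/12}$ for $\GL_n \times \GL_m$ when $m \mid n$.

The proof applies the $q$-analogue of Weyl differencing inside the $\GL_n \times \GL_n$ Rankin--Selberg integral, with the values of a character replaced by operators between representations of $\GL_n(\Z/q\Z)$. Its main ingredient is square-root cancellation in all $n$ variables of the resulting complete sum of operators.
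\end{abstract}

\maketitle

\section{Introduction}

\subsection{Subconvex Bounds for \texorpdfstring{$L$}{L}-Functions of Any Degree}

Our main result is a subconvex bound for character twists on $\GL_n$ whose strength is independent of $n$. Throughout, $n \geq 2$, automorphic representations are unitary and defined over $\Q$, and $L$-functions do not include their archimedean factors. \emph{Level one} means unramified at every prime.

\begin{theorem}
\label{thm:twists}
Let $\pi$ and $\pi'$ be cuspidal automorphic representations of level one of $\GL_n$ and $\GL_m$, where $m \mid n$. Let $\chi$ be a primitive Dirichlet character of conductor $q = q_1 q_2$, where $(q_1,q_2) = 1$ and $q_2$ is squarefree. Fix $t \in \R$.
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item We have that
\[L\left(\frac{1}{2} + it,\pi \otimes \chi\right) \ll_{\pi,t,\e} q^{\frac{n - 1}{4} + \e} \left(q_1^{1/2} + q_2^{1/4}\right).\]
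\item More generally, we have that
\[L\left(\frac{1}{2} + it,\pi \times \pi' \otimes \chi\right) \ll_{\pi,\pi',t,\e} q^{\frac{m(n - 1)}{4} + \e} \left(q_1^{1/2} + q_2^{1/4}\right)^m.\]
\end{enumerate}
\end{theorem}

The convexity bound in (1) is $q^{n/4 + \e}$, and we save a power of $q$ whenever $q^{\eta} \leq q_1 \leq q^{1/2 - \eta}$ for some $\eta > 0$. The best case is $q_1 \asymp q^{1/3}$, in which the two bounds read
\[q^{\frac{n}{4} - \frac{1}{12} + \e} \qquad \text{and} \qquad q^{\frac{mn}{4} - \frac{m}{12} + \e}.\]
A squarefree $q^{\eta}$-smooth integer has a divisor between $q^{(1 - 2\eta)/3}$ and $q^{(1 + \eta)/3}$, so for every such modulus the exponent in (1) is at most $n/4 - 1/12 + \eta/6 + \e$. Quadratic characters are allowed, and by \cite{NT21} we may take $\pi$ to be any symmetric power of a holomorphic eigenform of level one.

For $n = 1$, the bound in (1) is the $q$-aspect of a theorem of Heath-Brown \cite[Theorem 2]{H-B78}, which gives the Weyl exponent $1/6$. Ganguly, Humphries, Lin, and Nunes \cite{GHLN24} found a counterpart of that theorem for selfdual forms on $\GL_3$. Theorem \ref{thm:twists} supplies one in every degree and without selfduality.

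The proof does not require the form to be a twist. For $q > 1$, we say that a cuspidal automorphic representation $\Pi$ of $\GL_n$ is \emph{of type $q$} if it is unramified at each prime $p \nmid q$ and if, for each $p^{\beta} \parallel q$, one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $\Pi_p$ is the twist of an unramified representation by a character of conductor $p^{\beta}$;
\item $\beta = 1$, and $\Pi_p$ has depth zero and conductor $p^n$.
\end{enumerate}
Such a representation has conductor $q^n$ and trivial Euler factors at the primes dividing $q$.

\begin{theorem}
\label{thm:level}
Let $q = q_1 q_2$, $\pi'$, and $t$ be as in Theorem \ref{thm:twists}, and let $\Pi$ be of type $q$. Then
\[L\left(\frac{1}{2} + it,\Pi \times \pi'\right) \ll_{\Pi_{\infty},\pi',t,\e} q^{\frac{m(n - 1)}{4} + \e} \left(q_1^{1/2} + q_2^{1/4}\right)^m.\]
\end{theorem}

The implied constant depends on $\Pi$ only through its archimedean component, so this is a bound in the level aspect.

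\subsection{Differencing with Operator Coefficients}

\subsubsection{A Bound for a Complete Sum}

Heath-Brown's argument differences the sum $\sum_{v \leq \sqrt{q}} \chi(v)$ by multiples of $q_1$, completes modulo $q_2$, and applies Weil's bound. In our argument, $v$ runs over $\Z^n$, and $\chi(v)$ becomes a partial isometry $M_v$ between two representations of $\GL_n(\Z/q\Z)$, each of dimension roughly
\[D \coloneqq q^{\frac{n(n - 1)}{2}}.\]
The complete sum at a prime $p \mid q_2$ is then the operator
\[\Ac(h,w) = \frac{1}{p^n} \sum_{v \in \F_p^n} M_{v + h}^{\ast} M_v \, e\left(-\frac{v \cdot w}{p}\right).\]
Proposition \ref{prop:weil} states that for $(h,w) \neq (0,0)$, this has norm $O(p^{-n/2})$ after division by two weights that are bounded in mean square. It matters that we gain $p^{-1/2}$ in \emph{each} of the $n$ variables, because we shall take an $n$-th root at the end.

To prove this, we expand $\Ac(h,w)$ over the roughly $p^n$ generic representations $\tau$ of $\GL_n(\F_p)$. The local functional equations for $\GL_n \times \GL_n$ and $\GL_n \times \GL_{n - 1}$ show that the summand depends on $\tau$ essentially through a product of Gauss sums. The sum over $\tau$ then cancels by Deligne's theorem.

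\subsubsection{A Sketch of the Proof}

Take $m = 1$. We form vector-valued automorphic forms $\phi$ and $E$ of size about $1$, the first from $\Pi$ and the second from a minimal parabolic Eisenstein series. The Rankin--Selberg integral gives, roughly,
\[L\left(\frac{1}{2},\Pi\right)^n \approx D^{1/2} \int \langle E(g),F(g)\rangle \, dg, \qquad F(g) = q^{-\frac{n}{4}} \sum_{|vg| \leq \sqrt{q}} M_v \phi(g).\]
The triangle inequality gives $\|F\| \ll q^{n/4}$, which is exactly the convexity bound. Differencing improves this to $\|F\|^2 \ll q_1^n + q_2^{n/2}$, provided that the lattice $\Z^n g$ is not too skewed. The skewed lattices carry so little of the mass of $\phi$ that the triangle inequality suffices for them. No amplifier is used.

\subsubsection{A Comparison to Other Approaches}

The first moment method of \cite{Li11,Blo12a,GHLN24} needs nonnegative central values, and hence selfduality. Our positivity comes instead from the mean square of $F$, which is a second moment of $\GL_n \times \GL_n$ $L$-functions. The two approaches share one feature: as in \cite{GHLN24}, a factor of the modulus is used to enlarge the family and thereby shrink the off-diagonal contribution.

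Bounding $L$-functions through norms of products of automorphic forms is the method of Bernstein and Reznikov \cite{BR10} and of Michel and Venkatesh \cite{MV10}. The product of a cusp form on $\GL_n$ and a mirabolic Eisenstein series has been used to study second moments over long families by Blomer \cite{Blo12b}, Jana \cite{Jan22}, and Dobrowolski, Jana, and Nunes \cite{DJN26}. Locally, we use vectors of the kind introduced by Howe (see \cite{Bar05}), the comparison of finite and $p$-adic gamma factors through level zero lifts \cite{Ye19,YZ21}, and the combination of gamma factors with the Whittaker--Plancherel formula, as in \cite{JN21}. A related link between sums over generic representations and Kloosterman sheaves appears in work of Zelingher \cite{Zel23}.

\subsection{Previous Results}

Subconvexity for twists on $\GL_3$ is due to Blomer \cite{Blo12a} in the selfdual case and to Munshi in general, first for certain factorable moduli \cite{Mun15a} and then for primes \cite{Mun15b}. For prime moduli, later work has produced savings such as $q^{1/36}$ and $q^{1/32}$; see \cite{HN18,Lin21,Sha22}, and \cite{Ber26,Sch26} for number fields. For selfdual forms on $\GL_3$, the exponent $3/5$ of \cite{GHLN24} for smooth squarefree moduli is smaller than the exponent $2/3$ that we obtain for all forms.

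For general $n$, Nelson \cite{Nel21} proved subconvexity in the $t$-aspect, with a saving in the exponent of order $n^{-4}$. Marshall \cite{Mar23} and Hu and Nelson \cite{HuN23} treated unitary groups in the depth aspect and at even depth respectively, again with savings that decay with $n$. The twist problem on $\GL_n$ is posed in \cite[Section 1.2]{HuN23}, and Remarks 1.7--1.12 of that paper discuss why its method needs square conductors and so misses quadratic twists. We know of no published subconvex bound for twists of a general cusp form on $\GL_n$, $n \geq 4$, to squarefree moduli.

\subsection{Limitations}

Our bounds save nothing when $q$ is prime or a product of two primes of the same size. They are also not uniform in $t$, in contrast to those of \cite{GHLN24}. A hybrid version would require archimedean analogues of Sections \ref{sect:test}--\ref{sect:sumsII}, which we do not prove.

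\section{Test Vectors}
\label{sect:test}

Let $G = \GL_n$. Vectors are rows, and $e_n = (0,\ldots,0,1)$. We let $B$ be the upper triangular subgroup, $N$ its unipotent radical, and $P$ the stabiliser of $e_n$. We embed $H = \GL_{n - 1}$ in the upper left corner and put $N_H = N \cap H$. We write $w_0$ for the long Weyl element and $g^{\iota} = {}^t g^{-1}$. Inner products are linear in the first variable. Haar measures on $p$-adic groups give volume one to the $\Z_p$-points. In Sections \ref{sect:test}--\ref{sect:sumsII}, groups are taken over $\Q_p$ and implied constants depend only on $n$.

\subsection{The Operators \texorpdfstring{$M_v$}{Mv}}

Fix a prime power $p^{\beta} > 1$ and a character $\psi$ of $\Q_p$ of conductor $p^{\beta}\Z_p$, extended to $N$ in the usual way. Let $K = G(\Z_p)$, let $K^+$ be its principal congruence subgroup of level $p^{\beta}$, and let a bar over a group denote its points over $\Z/p^{\beta}\Z$. By a \emph{Whittaker vector}, we mean a $K^+$-fixed unit vector on which $\overline{N}$ acts by $\psi$.

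Let $\pi$ be an irreducible unitary generic representation of $G$, with Whittaker model $f \mapsto W_f$. By \cite{BZ76,Ber84}, we may scale this model so that $\RR_{\pi} f \coloneqq W_f|_H$ extends to a $P$-equivariant unitary map from the completion of $\pi$ onto $L^2(N_H \backslash H,\psi) = L^2(N \backslash P,\psi)$.

\begin{lemma}
\label{lem:support}\hspace{1em}
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item If $f$ is a Whittaker vector, then $W_f|_P$ is supported on $N(P \cap K^+)$. Hence $f$ is unique up to a scalar and generates an irreducible representation $\tau$ of $\overline{G}$.
\item If $f$ is $K^+$-fixed, $h \in H$, and $W_f(h) \neq 0$, then $|\det h| \leq 1$, with equality only if $h \in N_H H(\Z_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), suppose that $W_f(h) \neq 0$ with $h \in H$. Right translation by the last column of $N(\Z_p)$ shows that $\psi(e_{n - 1} h u) = \psi(e_{n - 1} u)$ for all integral columns $u$. So the last row of $h$ is congruent to $e_{n - 1}$ modulo $p^{\beta}$. After right multiplication by an element of $H \cap K^+$, it equals $e_{n - 1}$, and we repeat the argument in lower rank. Uniqueness follows from the injectivity of $\RR_{\pi}$, and irreducibility from uniqueness.

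For (2), write $h \in N_H \diag(a_1,\ldots,a_{n - 1}) H(\Z_p)$. Invariance under $N \cap K^+$, together with the normality of $K^+$ in $K$, forces $|a_1| \leq \cdots \leq |a_{n - 1}| \leq 1$.
\end{proof}

In the situation of (1), we call $\pi$ a \emph{lift} of $\tau$. We fix a Whittaker vector $f_{\tau}$ in each $\tau$, and in each lift we choose the phase of the Whittaker model so that $W_{f_{\tau}}(1) > 0$. This number then depends only on $p^{\beta}$ and $n$, and
\begin{equation}
\label{eqn:WonK}
W_f(k) = W_{f_{\tau}}(1) \langle kf,f_{\tau}\rangle \qquad (f \in \tau,\ k \in K).
\end{equation}

Let $\tau_1,\tau_2$ have lifts. For primitive $v \in (\Z/p^{\beta}\Z)^n$, we define $M_v^{\tau_1,\tau_2} : \tau_1 \to \tau_2$ by
\begin{equation}
\label{eqn:Mdef}
M_v^{\tau_1,\tau_2} f \coloneqq \sum_{\substack{g \in \overline{N} \backslash \overline{G} \\ e_n g = v}} \langle gf,f_{\tau_1}\rangle \, g^{-1} f_{\tau_2}.
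\end{equation}
For imprimitive $v$, we put $M_v^{\tau_1,\tau_2} = 0$. These operators do not depend on the lifts. Choosing $g_v \in K$ with $e_n g_v \equiv v$, we also define
\[B_j(v;f_1,f_2) \coloneqq \int\limits_{\substack{N_H \backslash H \\ |\det h| = p^{-j}}} W_{f_1}(hg_v) \overline{W_{f_2}(hg_v)} \, dh \qquad (j \geq 0,\ f_i \in \tau_i),\]
which may depend on the lifts when $j \geq 1$.

\begin{lemma}
\label{lem:M}
For primitive $v$, the operator $M_v^{\tau_1,\tau_2}$ is a partial isometry of rank $[\overline{P}:\overline{N}]$ with adjoint $M_v^{\tau_2,\tau_1}$. We have that
\[M_v^{\tau_2,\tau_3} M_v^{\tau_1,\tau_2} = M_v^{\tau_1,\tau_3}, \qquad M_{vk}^{\tau_1,\tau_2} = k^{-1} M_v^{\tau_1,\tau_2} k, \qquad \langle M_v^{\tau_1,\tau_2} f_1,f_2\rangle = B_0(v;f_1,f_2)\]
for $k \in K$. If $f_1$ or $f_2$ lies in the image of some $M_v$, then $B_j(v;f_1,f_2) = 0$ for $j \geq 1$.
\end{lemma}

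\begin{proof}
As $g$ runs over the range in \eqref{eqn:Mdef}, Lemma \ref{lem:support} (1) shows that the functions $\RR(g_v g^{-1} f_{\tau})$ have disjoint supports contained in $|\det h| = 1$. So the vectors $g^{-1} f_{\tau}$ are orthonormal. This gives every claim except the equivariance, which is clear from \eqref{eqn:Mdef}, and the formula for $B_0$, which follows from \eqref{eqn:WonK} and Lemma \ref{lem:support} (2).
\end{proof}

The functions $\wt{W}_f(g) \coloneqq W_f(w_0 g^{\iota})$ form a $\overline{\psi}$-Whittaker model of $g \mapsto \pi(g^{\iota})$, with Whittaker vector $w_0 f_{\tau}$. This model is normalised as above, since $\wt{W}_{w_0 f_{\tau}}(1) = W_{f_{\tau}}(1)$. We denote the corresponding objects by $\wt{\RR}_{\pi}$, $\wt{M}_w^{\tau_1,\tau_2}$, and $\wt{B}_j$.

\subsection{Level Zero Lifts}
\label{sect:lifts}

Let $\beta = 1$. We recall some standard facts; see \cite[Chapter IV]{Mac95} for the finite group and \cite{SZ08,BH11,YZ21} for the lifts.

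Cuspidal representations $\rho$ of $\GL_d(\F_p)$ correspond to Frobenius orbits of size $d$ of characters $\theta$ of $\F_{p^d}^{\times}$. We call $d$ the degree of $\rho$. Let $\pi_{\rho}$ be the depth zero supercuspidal representation of type $\rho$ on which the scalar $p$ acts trivially. Its central character is $\theta$ on $\Z_p^{\times}$. Its Langlands parameter is induced from a tame character $\wt{\theta}$ of the unramified extension of degree $d$, which is $\theta$ on units and whose value at $p$ depends only on $d$.

Irreducible generic representations $\tau$ of $\overline{G}$ correspond to sets of pairs $(\rho,\ell)$ with distinct $\rho$ and $\sum d\ell = n$. We call the set of these $\rho$ the \emph{support} of $\tau$. The Steinberg representation $\St$ corresponds to the single pair $(1,n)$. The dimension formula reads
\begin{equation}
\label{eqn:kappa}
\kappa_{\tau} \coloneqq \frac{\dim \tau}{[\overline{G}:\overline{N}]} = p^{-n} \prod_{(\rho,\ell)} \prod_{i = 1}^{\ell} (1 - p^{-di})^{-1}.
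\end{equation}
Taking $K^+$-invariants commutes with parabolic induction and sends the generalised Steinberg representation $\St_{\ell}(\pi_{\rho})$ to the finite representation attached to $(\rho,\ell)$. Hence the tempered representation $\pi_{\tau}$ induced from $\bigotimes \St_{\ell}(\pi_{\rho})$ is a lift of $\tau$ for which
\begin{equation}
\label{eqn:invariants}
\pi_{\tau}^{K^+} = \tau.
\end{equation}

\begin{lemma}
\label{lem:existence}
Let $\beta \geq 1$. If $\pi$ is unramified or satisfies \textup{(a)} or \textup{(b)}, then it is a lift of some $\tau$, and $\dim \tau \asymp [\overline{P}:\overline{N}] \asymp p^{\beta n(n - 1)/2}$. When $\beta = 1$, we have $\tau = \St$ in the unramified case, while in the other cases the support of $\tau$ does not contain $1$.
\end{lemma}

\begin{proof}
If $\pi$ is unramified or satisfies (a), then it is a full principal series, and $\pi^{K^+}$ is a twist of $\C[\overline{B} \backslash \overline{G}]$. This has a Whittaker vector supported on $\overline{B} w_0 \overline{N}$. In case (b), $\pi$ is induced from unramified twists of representations $\St_{\ell}(\pi_{\rho})$, and the conductor is $p^n$ precisely when no $\rho$ is $1$. Then $\pi^{K^+}$ is induced from a generic representation and so has a generic constituent with the same support. The upper bounds for $\dim \tau$ follow from these descriptions and \eqref{eqn:kappa}, and the lower bound from Lemma \ref{lem:M}.
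\end{proof}

\section{Character Sums I}
\label{sect:sumsI}

In this section and the next, $\beta = 1$, and $B_j,\wt{B}_j$ are formed with the lifts $\pi_{\tau}$. We first evaluate the analogues of Gauss sums, namely
\[\wt{Q}_w^{\tau_1,\tau_2} \coloneqq p^{-\frac{n}{2}} \sum_{v \in \F_p^n} \psi(-v \cdot w) M_v^{\tau_1,\tau_2}, \qquad Q_v^{\tau_1,\tau_2} \coloneqq p^{-\frac{n}{2}} \sum_{w \in \F_p^n} \psi(v \cdot w) \wt{M}_w^{\tau_1,\tau_2}.\]

Put
\[\Psi(s,\Phi) \coloneqq \int_{N \backslash G} W_{f_1}(g) \overline{W_{f_2}(g)} \Phi(e_n g) |\det g|^s \, dg,\]
and define $\wt{\Psi}$ likewise with $\wt{W}$. By \cite{JPSS83}, these converge for $\Re(s) > 0$, their quotients by the corresponding $L$-factors are Laurent polynomials in $p^{-s}$, and
\begin{equation}
\label{eqn:FE}
\wt{\Psi}(1 - s,\widehat{\Phi}) = \Gamma(s) \Psi(s,\Phi), \qquad \Gamma(s) \coloneqq \omega_{\tau_2}(-1)^{n - 1} \gamma(s,\pi_{\tau_1} \times \wt{\pi}_{\tau_2},\psi).
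\end{equation}
Here $\omega_{\tau}$ is the central character of $\pi_{\tau}$.\footnote{Other sign conventions alter $\Gamma(s)$ by powers of $\omega_{\tau_i}(-1)$, which affects none of our arguments.} We regard functions on $\F_p^n$ as functions supported on $\Z_p^n$. By our choice of $\psi$, the self-dual Fourier transform then becomes the unitary Fourier transform on $\F_p^n$.

Again by our choice of $\psi$, a ramified tame character has constant gamma factor, while the unramified character with $p \mapsto z$ has gamma factor $p^{1/2}(1 - zp^{-s})/(zp^{1 - s} - 1)$. So $1/\Gamma(s)$ is regular at $p^{-s} = 0$. By temperedness it is holomorphic for $\Re(s) > 0$, where we may write
\[\frac{1}{\Gamma(s)} = \sum_{j = 0}^{\infty} c_j(\tau_1,\tau_2) p^{-js}.\]
On the line $\Re(s) = 1/2$, we have $|\Gamma(s)| = 1$. On the line $\Re(s) = 1/2 - 1/(6\log p)$, the $L$-factors and $\e$-factor are all $\asymp 1$. Thus
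\begin{equation}
\label{eqn:cj}
|c_j(\tau_1,\tau_2)|^2 \ll p^j e^{-j/3}.
\end{equation}
If $\tau_1$ and $\tau_2$ have disjoint supports, then $\Gamma(s)$ is constant.

\begin{lemma}
\label{lem:Gauss}
For $v,w \neq 0$, we have that
\[\langle \wt{Q}_w^{\tau_1,\tau_2} f_1,f_2\rangle = \sum_{j = 0}^{\infty} c_j(\tau_1,\tau_2) \wt{B}_j(w;f_1,f_2), \qquad \langle Q_v^{\tau_1,\tau_2} f_1,f_2\rangle = \sum_{j = 0}^{\infty} \overline{c_j(\tau_1,\tau_2)} B_j(v;f_1,f_2).\]
\end{lemma}

\begin{proof}
For a function $\Phi$ on $\F_p^n$, the Iwasawa decomposition shows that the part of $\Psi(s,\Phi)$ with $e_n g$ primitive is
\begin{equation}
\label{eqn:Iwasawa}
\frac{1}{p^n - 1} \sum_{v \neq 0} \Phi(v) \sum_{j = 0}^{\infty} p^{j(1 - s)} B_j(v;f_1,f_2).
\end{equation}
The remaining part is $\Phi(0) p^{-ns}$ times a power series in $p^{-s}$. Take $\widehat{\Phi} = \delta_w$ in \eqref{eqn:FE}, divide by $\Gamma(s)$, and compare the constant terms of the Laurent expansions in $0 < \Re(s) < 1$. This gives the first identity. For the second, take $\Phi = \delta_v$, replace $s$ by $1 - s$, and use $\Gamma(1 - s) = 1/\overline{\Gamma(\overline{s})}$.
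\end{proof}

We now fix a generic $\tau_0$ whose support does not contain $1$. For $v \neq 0$, we define a positive operator $T_v$ on $\tau_0$ by
\[\|T_v f\|^2 \coloneqq \sum_{j = 0}^{\infty} p^j e^{-j/3} B_j(v;f,f),\]
and we define $\wt{T}_w$ likewise. We put $T_0 = \wt{T}_0 = p^{n/2}$. Since $\sum_j B_j(v;f,f) = \|f\|^2$, all of these operators are at least $1$. They satisfy $T_{vk} = k^{-1} T_v k$ and $\wt{T}_{wk^{\iota}} = k^{-1} \wt{T}_w k$, and so are unchanged when $v$ or $w$ is multiplied by a unit.

\begin{lemma}
\label{lem:trace}
For $v,w \neq 0$, the series above converge, and $\tr T_v^2,\ \tr \wt{T}_w^2 \ll \dim \tau_0$.
\end{lemma}

\begin{proof}
Let $b_j$ be the average of $B_j(v;f,f)$ over an orthonormal basis of $\tau_0$. This is independent of $v$, and $b_0 \leq 1$. By \eqref{eqn:Iwasawa}, the corresponding average of $\Psi(s,1_{\Z_p^n})$ is
\[(1 - p^{-ns})^{-1} \sum_{j = 0}^{\infty} b_j p^{j(1 - s)} = R(p^{-s}) L(s,\pi_{\tau_0} \times \wt{\pi}_{\tau_0})\]
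for some polynomial $R$. This $L$-factor is $\prod_{(\rho,\ell)} \prod_{i = 0}^{\ell - 1} (1 - p^{-d(s + i)})^{-1}$, which has degree $n$. As the parameter is tame, the $\e$-factor is therefore a constant times $p^{ns}$. The Fourier transform of $1_{\Z_p^n}$ is $p^{n/2} 1_{p\Z_p^n}$, so $\wt{\Psi}(1 - s,\widehat{\Phi})$ is $p^{ns}$ times a power series in $p^s$. By \eqref{eqn:FE}, $R(p^{-s})$ is also a power series in $p^s$, so that $R = b_0$. Comparing coefficients gives $b_j \ll (j + 1)^n p^{-j}$, which suffices. The same argument applies to $\wt{T}_w$.
\end{proof}

\section{Character Sums II}
\label{sect:sumsII}

We turn to the correlation sum
\[\Ac(h,w) \coloneqq p^{-n} \sum_{v \in \F_p^n} \psi(-v \cdot w) \, (M_{v + h}^{\tau_0,\St})^{\ast} M_v^{\tau_0,\St}.\]

\begin{proposition}
\label{prop:weil}
For all $h,w \in \F_p^n$, each of the operators
\[T_h^{-1} \Ac(h,w) \wt{T}_w^{-1}, \qquad \Ac(0,w) \wt{T}_w^{-1}, \qquad T_h^{-1} \Ac(h,0)\]
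has norm $O(p^{-n/2})$.
\end{proposition}

We begin with an exact identity.

\begin{lemma}
\label{lem:expansion}
For $f,f' \in \tau_0$, we have that
\[\langle \Ac(h,w) f,f'\rangle = \overline{c_0(\tau_0,\St)} \sum_{\tau} \kappa_{\tau} \, c_0(\tau,\St) \, \langle \wt{Q}_w^{\tau_0,\tau} f,Q_h^{\tau_0,\tau} f'\rangle,\]
where $\tau$ runs over the irreducible generic representations of $\overline{G}$. Moreover,
\begin{equation}
\label{eqn:axes}
\Ac(0,w) = p^{-\frac{n}{2}} \wt{Q}_w^{\tau_0,\tau_0}, \qquad \Ac(h,0) = p^{-\frac{n}{2}} (Q_h^{\tau_0,\tau_0})^{\ast}.
\end{equation}
\end{lemma}

\begin{proof}
The supports of $\tau_0$ and $\St$ are disjoint. Hence $|c_0(\tau_0,\St)| = 1$ and
\begin{equation}
\label{eqn:disjoint}
\wt{Q}_u^{\tau_0,\St} = c_0(\tau_0,\St) \wt{M}_u^{\tau_0,\St}.
\end{equation}
This follows from Lemma \ref{lem:Gauss} for $u \neq 0$ and from Schur's lemma for $u = 0$. The first identity in \eqref{eqn:axes} is immediate, and the second follows from \eqref{eqn:disjoint} and Parseval's identity.

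By Fourier inversion on $\overline{G}$, the function $\sum_{\tau} \kappa_{\tau} \langle gf_{\tau},f_{\tau}\rangle$ equals $\psi(g)$ on $\overline{N}$ and vanishes elsewhere. Together with \eqref{eqn:Mdef}, this gives
\[\sum_{\tau} \kappa_{\tau} M_{v'}^{\tau,\St} M_v^{\tau_0,\tau} = \delta_{v,v'} M_v^{\tau_0,\St}.\]
Put $\xi_{\tau} \coloneqq \wt{Q}_w^{\tau_0,\tau} f$. We separate variables with this relation and apply Parseval's identity in $v'$:
\begin{align*}
\langle \Ac(h,w) f,f'\rangle & = p^{-\frac{n}{2}} \sum_{\tau} \kappa_{\tau} \sum_{v'} \langle M_{v'}^{\tau,\St} \xi_{\tau},M_{v' + h}^{\tau_0,\St} f'\rangle \\
& = p^{-\frac{n}{2}} \sum_{\tau} \kappa_{\tau} \sum_{u} \langle \wt{Q}_u^{\tau,\St} \xi_{\tau},\psi(h \cdot u) \wt{Q}_u^{\tau_0,\St} f'\rangle.
\end{align*}
We insert \eqref{eqn:disjoint}. The second vector then lies in the image of $\wt{M}_u$, so only the term $j = 0$ survives in Lemma \ref{lem:Gauss}. That is,
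\[\langle \wt{Q}_u^{\tau,\St} \xi_{\tau},\wt{M}_u^{\tau_0,\St} f'\rangle = c_0(\tau,\St) \langle \xi_{\tau},\wt{M}_u^{\tau_0,\tau} f'\rangle.\]
Summing over $u$ completes the proof.
\end{proof}

Cancellation in the sum over $\tau$ comes from the next two lemmata. For a multiplicative character $\eta$ of a finite extension $\F'$ of $\F_p$, let $g(\eta) \coloneqq |\F'|^{-1/2} \sum_{y \neq 0} \eta(y) \psi(\tr y)$. Let $\F = \F_{p^d}$ with $d \leq n$. A \emph{Gauss monomial} is a function of characters $\theta$ of $\F^{\times}$ of the shape
\[a(\theta) = c \, \theta(x) \prod_i g\big((\theta \circ \Nm_{\F_i/\F}) \eta_i\big) \prod_j \overline{g\big((\theta \circ \Nm_{\F_j'/\F}) \eta_j'\big)}, \qquad |c| = 1,\quad x \in \F^{\times}.\]
Here $\eta_i,\eta_j'$ are characters of extensions $\F_i,\F_j'$ of $\F$, and $A \coloneqq \sum_i [\F_i:\F]$ and $A' \coloneqq \sum_j [\F_j':\F]$ are $O(1)$. We call $A - A'$ the \emph{weight}. Weights add under multiplication. They change sign under complex conjugation and under $\theta \mapsto \overline{\theta}$.

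\begin{lemma}
\label{lem:Deligne}
A Gauss monomial of nonzero weight satisfies $\sum_{\theta} a(\theta) \ll p^{d/2}$.
\end{lemma}

\begin{proof}
After opening the Gauss sums, we obtain $c(|\F| - 1)|\F|^{-(A + A')/2}$ times a character sum over a variety of dimension $A + A' - 1$. Over $\overline{\F}$, this variety is the torus $x y_1 \cdots y_A = z_1 \cdots z_{A'}$, and the summand comes from a Kummer sheaf tensored with the Artin--Schreier sheaf of $\sum y_i - \sum z_j$.

Since $A \neq A'$, a face of the Newton polytope that misses the origin cannot contain all $A + A'$ monomials. Any $A + A' - 1$ of them are coordinates on the torus, so the phase is nondegenerate. By \cite{DL91,Fu09}, the compactly supported cohomology is then concentrated in the middle degree and has bounded dimension. This is a geometric statement, so it holds for our form of the torus. Deligne's theorem \cite{Del80} bounds the character sum by $O(|\F|^{(A + A' - 1)/2})$.
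\end{proof}

\begin{lemma}
\label{lem:gamma}
Let $\sigma$ be an irreducible tempered representation of $\GL_{n'}(\Q_p)$ with $n' \leq n$, and let $b$ be the dimension of the tame part of its Langlands parameter. Then, for all but $O(1)$ cuspidal $\rho$ of degree $d$, the function $\gamma(1/2,\pi_{\rho} \times \sigma,\psi)$ agrees with a Gauss monomial in $\theta$ of weight $-b$.
\end{lemma}

\begin{proof}
Gamma factors are multiplicative, are inductive up to constants, and depend only on the underlying representation of the Weil group. So, up to a constant, we must compute the gamma factor of $\wt{\theta} \otimes \varphi$ over the unramified extension of degree $d$, where $\varphi$ is the restriction of the parameter of $\sigma$. The totally wild part of $\varphi$ contributes a constant times $\wt{\theta}(y)$, with $y$ independent of $\theta$, by \cite[Th\'{e}or\`{e}me 4.6]{DH81}. The tame part is a sum of representations induced from tame characters $\eta_i$ of unramified extensions. Each contributes a constant times $g(\overline{(\theta \circ \Nm) \eta_i})$, unless this character is trivial on units. The overall constant has modulus one because the gamma factor does.
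\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weil}]
If $h = w = 0$, we use $\|\Ac(0,0)\| \leq 1$. If exactly one of them is zero, we use \eqref{eqn:axes}, Lemma \ref{lem:Gauss}, \eqref{eqn:cj}, and the Cauchy--Schwarz inequality. As $T_h,\wt{T}_w \geq 1$, it remains to show that
\begin{equation}
\label{eqn:goal}
\langle \Ac(h,w) f,f'\rangle \ll p^{-\frac{n}{2}} \|\wt{T}_w f\| \, \|T_h f'\| \qquad (h,w \neq 0).
\end{equation}

Call $\rho$ \emph{special} if it is $1$ or lies in the support of $\tau_0$. We split the sum in Lemma \ref{lem:expansion} into $O(1)$ classes, by fixing the pairs $(\rho,\ell)$ of $\tau$ with $\rho$ special and the multiset of values $(d,\ell)$ of the other pairs. We work in one class. By \eqref{eqn:kappa}, $\kappa_{\tau}$ is a constant of size $O(p^{-n})$ on it. By the multiplicativity of gamma factors,
\[c_j(\tau_0,\tau) = u(\tau) c_j, \qquad c_0(\tau,\St) = u'(\tau) c',\]
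where $c_j$ and $c' \ll 1$ depend only on the class. The factors $u(\tau)$ and $u'(\tau)$ are products over the nonspecial pairs of constants of modulus one, namely inverse gamma factors against $\pi_{\tau_0}$ and $\pi_{\St}$ respectively, up to central signs.

Let $C$ be multiplication by $c_j$ on the subset $|\det| = p^{-j}$ of $H$, and put
\[\xi \coloneqq C \wt{\RR}_{\pi_{\tau_0}}(g_w^{\iota} f), \qquad \xi' \coloneqq \overline{C} \RR_{\pi_{\tau_0}}(g_h f').\]
These do not depend on $\tau$, and by \eqref{eqn:cj}, $\|\xi\| \ll \|\wt{T}_w f\|$ and $\|\xi'\| \ll \|T_h f'\|$. Lemma \ref{lem:Gauss} says that $\wt{Q}_w^{\tau_0,\tau} f$ and $Q_h^{\tau_0,\tau} f'$ are the orthogonal projections to $\tau$ of
\[u(\tau) \, \pi_{\tau}({}^t g_w) \wt{\RR}_{\pi_{\tau}}^{-1} \xi \qquad \text{and} \qquad \overline{u(\tau)} \, \pi_{\tau}(g_h^{-1}) \RR_{\pi_{\tau}}^{-1} \xi'.\]
By \eqref{eqn:invariants}, this projection is the average over $K^+$. So, with $dk$ a probability measure,
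\begin{equation}
\label{eqn:inner}
\langle \wt{Q}_w^{\tau_0,\tau} f,Q_h^{\tau_0,\tau} f'\rangle = u(\tau)^2 \int_{K^+} \langle \RR_{\pi_{\tau}} \pi_{\tau}(g_h k \, {}^t g_w) \wt{\RR}_{\pi_{\tau}}^{-1} \xi,\xi'\rangle \, dk.
\end{equation}

For almost every $k$, the lower right entry $z$ of $g_h k \, {}^t g_w$ is nonzero, even if $h \cdot w = 0$ in $\F_p$. We may then write $g_h k \, {}^t g_w = z x_1 x_2^{\iota}$ with $x_1,x_2 \in P$. If $r$ denotes right translation on $N \backslash P$, the operator in \eqref{eqn:inner} is
\[\omega_{\tau}(z) \, r(x_1) \RR_{\pi_{\tau}} \wt{\RR}_{\pi_{\tau}}^{-1} r(x_2).\]
The Whittaker--Plancherel theorem \cite{Dlm13} decomposes $L^2(N_H \backslash H,\psi)$ as a direct integral of tempered representations $\sigma$ of $H$. The $\sigma$-components of $\RR_{\pi_{\tau}} f$ and $\wt{\RR}_{\pi_{\tau}} f$ are given by $\GL_n \times \GL_{n - 1}$ zeta integrals at $s = 1/2$, which converge absolutely. Their functional equation \cite{JPSS83} therefore states that
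\[\RR_{\pi_{\tau}} \wt{\RR}_{\pi_{\tau}}^{-1} = \gamma(1/2,\pi_{\tau} \times \wt{\sigma},\psi)^{-1} \circ \mathcal{J},\]
where the first factor is a spectral multiplier and $\mathcal{J}$ is a unitary operator independent of $\tau$. Since $r(x_1)$ and $r(x_2)$ are also unitary and independent of $\tau$, the bound \eqref{eqn:goal} will follow from
\begin{equation}
\label{eqn:tausum}
\sum_{\tau \text{ in the class}} u(\tau)^2 u'(\tau) \omega_{\tau}(z) \gamma(1/2,\pi_{\tau} \times \wt{\sigma},\psi)^{-1} \ll p^{\frac{n}{2}},
\end{equation}
uniformly in $\sigma$ and $z$.

The summand is a product of factors $\alpha(\rho,\ell)$ of modulus one, one for each pair of $\tau$, and the special pairs are fixed. By Lemma \ref{lem:gamma}, outside $O(1)$ exceptions, $\alpha(\rho,1)$ is a Gauss monomial of weight $\pm 2n \pm n \pm b$ with $0 \leq b \leq n - 1$. This weight is nonzero for every choice of signs. Only $O(p^{d/2})$ characters $\theta$ have a Frobenius orbit of size less than $d$, so Lemma \ref{lem:Deligne} gives
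\begin{equation}
\label{eqn:primesum}
\sum_{\rho \text{ nonspecial of degree } d} \alpha(\rho,1) \ll p^{\frac{d}{2}}.
\end{equation}

Up to a bounded factor, \eqref{eqn:tausum} is the sum of $\prod_i \alpha(\rho_i,\ell_i)$ over distinct nonspecial $\rho_i$ of given degrees $d_i$. We remove the distinctness by inclusion--exclusion. This leaves $O(1)$ products of sums $\sum_{\rho} \prod_{i \in S} \alpha(\rho,\ell_i)$, where $S$ runs over the blocks of a partition of the indices and $d_i = d$ on $S$. Each such sum is $O(p^{d \sum_{i \in S} \ell_i/2})$, by \eqref{eqn:primesum} if $\sum_{i \in S} \ell_i = 1$ and trivially otherwise. Since $\sum_i d_i \ell_i \leq n$, we obtain \eqref{eqn:tausum}.
\end{proof}

\section{The Rankin--Selberg Period}
\label{sect:period}

We now take up the setting of Theorem \ref{thm:level}. After shifting $t$, we may assume that the central characters of $\Pi$ and $\pi'$ are trivial on $\R_{>0}$. Implied constants may depend on $\pi'$, $\e$, and the archimedean data. A product over $p \mid q$ of factors $\asymp 1$ is written as $q^{o(1)}$.

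\subsection{Vector-Valued Forms}

Fix a character $\bigotimes \psi_p$ of $\Q \backslash \A$ that is unramified at every prime. For $p^{\beta} \parallel q$, we apply Section \ref{sect:test} with $\psi(x) = \psi_p(x/p^{\beta})$. To return to the $\psi_p$-model, we let $W_f^{\flat}(g)$ be the positive multiple of $W_f(ag)$ that has the same norm as $W_f$, where $a = \diag(p^{\beta(n - 1)},\ldots,p^{\beta},1)$. Then
\begin{equation}
\label{eqn:flat}
\int_{N_H \backslash H} W_{f_1}^{\flat}(hg_v) \overline{W_{f_2}^{\flat}(hg_v)} |\det h|^{s - 1} \, dh = p^{\frac{\beta n(n - 1)}{2}(s - 1)} \sum_{j = 0}^{\infty} p^{j(1 - s)} B_j(v;f_1,f_2).
\end{equation}

Put $r = n/m$, and let $\Lambda$ be the set of $\lambda \in (i\R)^r$ with $\sum \lambda_j = 0$ and $|\lambda_j| \leq 1$. Let $\II_{\lambda}$ be the representation of $G(\A)$ unitarily induced from $\bigotimes_j \wt{\pi}' |\det|^{\lambda_j}$. Its local components are irreducible, unitary, and generic. We realise it in the compact picture, so that its space does not depend on $\lambda$. When $r = 1$, the set $\Lambda$ is a point of mass one, and the Eisenstein series below are cusp forms.

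By Lemma \ref{lem:existence}, $\Pi_p$ and $\II_{\lambda,p}$ are lifts for each $p \mid q$. Let $U$ and $V$ be the tensor products over $p \mid q$ of the corresponding finite representations, and let $M_v : U \to V$, for $v \in \Z^n$, be the tensor product of the operators \eqref{eqn:Mdef}. None of these depends on $\lambda$. The dimensions of $U$ and $V$, and the rank of each nonzero $M_v$, are $Dq^{o(1)}$.

Fix a Whittaker function $W_{\infty}$ of $\Pi_{\infty}$ and a vector $\varphi_{\infty}$ in the space of $\II_{\lambda,\infty}$, both $\mathrm{O}(n)$-finite, and a Schwartz function $\Phi$ on $\R^n$. For $f \in U$, let $\phi_f \in \Pi$ have Whittaker function $W_{\infty} W_f^{\flat} \prod_{p \nmid q} W_p^{\circ}$, where $W_p^{\circ}$ is spherical and $W_p^{\circ}(1) = 1$. For $f \in V$, let $E_{f,\lambda}$ be the Eisenstein series attached to $\varphi_{\infty} \otimes f$ and to spherical unit vectors at the other primes.

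The Whittaker function of $E_{f,\lambda}$ is $c(\lambda) W_{\lambda} W_f^{\flat} \prod_{p \nmid q} W_p^{\circ}$, where $W_{\lambda}$ is the Jacquet integral of $\varphi_{\infty}$. Comparing with the vector that is spherical at all primes, for which the formula of \cite[Chapter 7]{Sha10} applies, we find that
\[|c(\lambda)| \asymp \mu(\lambda) \prod_{p \mid q} \|W_p^{\circ}\| = q^{o(1)} \mu(\lambda), \qquad \mu(\lambda) \coloneqq \prod_{i < j} |L(1 + \lambda_i - \lambda_j,\pi' \times \wt{\pi}')|^{-1}.\]
Here $\|W_p^{\circ}\|^2 = (1 - p^{-n}) L_p(1,\II_{\lambda} \times \wt{\II}_{\lambda})$, which is $\asymp 1$ by \cite{LRS99}. The function $\mu$ is bounded on $\Lambda$, and $\mu(\lambda) \asymp \prod_{i < j} |\lambda_i - \lambda_j|$ near $0$.

We define $\phi(g) \in U$ and $E_{\lambda}(g) \in V$ by
\[\langle f,\phi(g)\rangle = D^{-1/2} \phi_f(g), \qquad \langle f,E_{\lambda}(g)\rangle = D^{-1/2} E_{f,\lambda}(g).\]
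Let $\XX$ be the quotient of $\{g \in G(\R) : |\det g| = 1\}$ by $G(\Z)$, with its invariant probability measure. For $X > 0$, we put
\[F_X(g) \coloneqq X^{-\frac{n}{2}} \sum_{v \in \Z^n} \overline{\Phi}\left(\frac{vg}{X}\right) M_v \phi(g), \qquad I(X,\lambda) \coloneqq \int_{\XX} \langle E_{\lambda}(g),F_X(g)\rangle \, dg.\]
The integrand is well defined on $\XX$: for $\gamma \in G(\Z)$, we have $\phi(\gamma g) = \gamma \phi(g)$, and the same holds for $E_{\lambda}$ and, by Lemma \ref{lem:M}, for $F_X$. Each of these extends to $G(\Q) \backslash G(\A)$, invariantly under $\R_{>0}$, by the rule $F(gk) = k^{-1} F(g)$ for $k \in G(\widehat{\Z})$.

\subsection{Unfolding}

Let $\Psi_{\infty}(s,\lambda)$ be the archimedean Rankin--Selberg integral of $W_{\infty}$, $\overline{W_{\lambda}}$, and $\Phi$. The function
\[\ZZ(s,\lambda) \coloneqq \Psi_{\infty}(s,\lambda) \prod_{j = 1}^{r} L(s - \lambda_j,\Pi \times \pi')\]
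is entire, since $\Pi$ is ramified and $\pi'$ is not, and it decays rapidly in vertical strips \cite{Jac09,CPS04}. We put
\[S(X,\lambda) \coloneqq \frac{1}{2\pi i} \int_{3 - i\infty}^{3 + i\infty} \ZZ(s,\lambda) (DX^n)^{s - \frac{1}{2}} \, ds.\]

\begin{lemma}
\label{lem:unfold}
We have that $\mu(\lambda) |S(X,\lambda)| \ll q^{\e} D^{1/2} |I(X,\lambda)|$.
\end{lemma}

\begin{proof}
With $f$ running over an orthonormal basis of $V$, we have
\[\langle E_{\lambda},M_v \phi\rangle = D^{-1} \sum_f \phi_{M_v^{\ast} f} \overline{E_{f,\lambda}}.\]
After splitting $v$ into classes modulo $q$, we see that $\int_0^{\infty} I(X,\lambda) X^{-n(s - 1/2)} \, dX/X$ is a finite sum of global Rankin--Selberg integrals, which we unfold \cite{JS81}. The places not dividing $q$ give $\ZZ(s,\lambda)$, since the Euler factors at $p \mid q$ are trivial. By \eqref{eqn:flat} and Lemma \ref{lem:M}, the primes dividing $q$ give
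\[D^{s - 2} \sum_f \langle M_{e_n} M_{e_n}^{\ast} f,f\rangle = D^{s - 2} \operatorname{rank} M_{e_n}.\]
So the Mellin transform is $D^{s - 1} \ZZ(s,\lambda)$ times a factor that is independent of $s$ and has modulus $q^{o(1)} \mu(\lambda)$. The result follows by Mellin inversion.
\end{proof}

\section{Bounds for Second Moments}

Put $\Omega(x) \coloneqq (1 + |x|)^{-n - 1}$ for $x \in \R^n$. For $v,w \in \Z^n$, we now write $T_v,\wt{T}_w$ for the operators on $U$ given by the tensor products of the local operators over $p \mid q_2$.

\begin{lemma}
\label{lem:RS}
For $0 < R \leq q$ and $\lambda \in \Lambda$, the integral over $\XX$ of each of
\[\sum_{v \neq 0} \Omega\left(\frac{vg}{R}\right) \|T_v \phi(g)\|^2, \qquad \sum_{w \neq 0} \Omega\left(\frac{wg^{\iota}}{R}\right) \|\wt{T}_w \phi(g)\|^2, \qquad \sum_{v \neq 0} \Omega\left(\frac{vg}{R}\right) \|M_v^{\ast} E_{\lambda}(g)\|^2\]
is $O(R^n q^{\e})$. The same holds with $T_v$ and $\wt{T}_w$ omitted, and $\int_{\XX} \|\phi\|^2 \ll q^{\e}$.
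\end{lemma}

\begin{proof}
Let $s = 1 + \e$ with $\e$ small, so that $\Omega(x) \leq |x|^{-ns}$. If $v = dv_0$ with $v_0$ primitive, then $\|T_v \phi\|^2 \leq (d,q_2)^n \|T_{v_0} \phi\|^2$, and $\sum_d (d,q_2)^n d^{-ns} \ll q^{\e}$. For the first sum, it therefore suffices to bound
\[\int_{\XX} \sum_{v \text{ primitive}} |vg|^{-ns} \|T_v \phi(g)\|^2 \, dg.\]
Up to a constant, this is a Rankin--Selberg integral whose Schwartz function is a Gaussian at infinity and is supported on primitive vectors at each prime. We unfold it. The archimedean factor is $O(1)$. The primes $p \nmid q$ contribute at most $L(s,\Pi \times \wt{\Pi})$, which is $O(q^{\e})$ by \cite{Li10}. By \eqref{eqn:flat}, the primes $p \mid q$ contribute at most $D^{s - 2} \tr T_{e_n}^2$, which is $q^{O(\e)}$ by Lemma \ref{lem:trace}.

For the second sum, we argue in the same way with $g \mapsto \phi(g^{\iota})$, whose Whittaker functions are the $\wt{W}$.

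For the third sum, we again reduce to primitive $v$ and unfold to $P(\Q) \backslash G(\A)$. By equivariance, we may assume that $g_p \in P(\Q_p)$ for all $p \mid q$. The integrand then involves only those $|E_{f,\lambda}(g)|^2$ with $f$ in the image of $M_{e_n}$. At any $p \mid q$, such an $f$ lies in the $P(\Q_p)$-submodule $C_c^{\infty}(N \backslash P,\psi)$ of the Kirillov model, whose Jacquet modules along all proper standard parabolic subgroups of $G$ vanish \cite{BZ76}. So all constant terms of $E_{f,\lambda}$ vanish at these $g$. We may thus apply Parseval's identity column by column, exactly as for a cusp form, with every term nonnegative. The result is $\ll q^{O(\e)} |c(\lambda)|^2 L(s,\II_{\lambda} \times \wt{\II}_{\lambda}) \ll q^{O(\e)}$.

The last claims hold because $T_v,\wt{T}_w \geq 1$ and because $\Z^n g$ always contains a nonzero vector of length $O(1)$.
\end{proof}

The function $\Omega$ has a majorant whose Fourier transform is supported in the open unit ball, namely its convolution with a suitable nonnegative Schwartz function. Poisson summation then gives
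\begin{equation}
\label{eqn:count}
\sum_{v \in \Z^n} \Omega\left(\frac{vg}{R}\right) \ll R^n \, \#\{w \in \Z^n : |wg^{\iota}| < 1/R\}.
\end{equation}
Let $\XX_Y \subset \XX$ be the compact set on which neither $\Z^n g$ nor $\Z^n g^{\iota}$ has a nonzero vector shorter than $1/Y$. We come to the differencing step.

\begin{proposition}
\label{prop:differencing}
Let $q_1 \leq X \leq \sqrt{q}$ and $Y = X/q_1$. Then
\[\int_{\XX_Y} \|F_X(g)\|^2 \, dg \ll q^{\e} \left(q_1^n + q_2^{n/2}\right).\]
\end{proposition}

\begin{proof}
Write $M_v = M_v^{(1)} \otimes M_v^{(2)}$ according to $q = q_1 q_2$. The first factor depends only on $v$ modulo $q_1$ and has norm at most $1$. By the Cauchy--Schwarz inequality,
\[\|F_X(g)\|^2 \leq \frac{q_1^n}{X^n} \sum_{b \in (\Z/q_1\Z)^n} \Bigg\|\sum_{v \equiv b \, (\mathrm{mod}\ q_1)} \overline{\Phi}\left(\frac{vg}{X}\right) (1 \otimes M_v^{(2)}) \phi(g)\Bigg\|^2.\]
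We open the square, write the second variable as $v + q_1 h$, and apply Poisson summation in $v$ modulo $q_2$. With $Z \coloneqq q_2/X$, so that $Z \geq Y \geq 1$, the right-hand side becomes
\[q_1^n \sum_{h,w \in \Z^n} \Xi\left(\frac{hg}{Y},\frac{wg^{\iota}}{Z}\right) \langle \Ac_{q_2}(q_1 h,w) \phi(g),\phi(g)\rangle,\]
where
\begin{align*}
\Xi(x,y) & \coloneqq \int_{\R^n} \overline{\Phi}(u) \Phi(u + x) e(u \cdot y) \, du \ll \Omega(x) \Omega(y), \\
\Ac_{q_2}(h,w) & \coloneqq \frac{1}{q_2^n} \sum_{v \in (\Z/q_2\Z)^n} e\left(-\frac{v \cdot w}{q_2}\right) 1 \otimes M_{v + h}^{(2)\ast} M_v^{(2)}.
\end{align*}

By the Chinese remainder theorem, $\Ac_{q_2}(h,w)$ is a tensor product of the operators of Section \ref{sect:sumsII}, with $w$ multiplied by a unit at each prime. Their hypotheses hold by Lemma \ref{lem:existence}. Operator norms are multiplicative under tensor products, so Proposition \ref{prop:weil} gives
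\[\|F_X(g)\|^2 \ll q_1^n \|\phi\|^2 + q^{\e} q_1^n q_2^{-\frac{n}{2}} \left(\Sigma \wt{\Sigma} + \|\phi\| \wt{\Sigma} + \Sigma \|\phi\|\right).\]
The four terms come from $h = w = 0$, from $h,w \neq 0$, from $h = 0 \neq w$, and from $w = 0 \neq h$, and
\[\Sigma \coloneqq \sum_{h \neq 0} \Omega\left(\frac{hg}{Y}\right) \|T_h \phi(g)\|, \qquad \wt{\Sigma} \coloneqq \sum_{w \neq 0} \Omega\left(\frac{wg^{\iota}}{Z}\right) \|\wt{T}_w \phi(g)\|.\]
For $g \in \XX_Y$, the weights in these sums have total mass $O(Y^n)$ and $O(Z^n)$ by \eqref{eqn:count}. By the Cauchy--Schwarz inequality and Lemma \ref{lem:RS}, the norms of $\Sigma$ and $\wt{\Sigma}$ in $L^2(\XX_Y)$ are $O(Y^n q^{\e})$ and $O(Z^n q^{\e})$. It remains to observe that $YZ = q_2/q_1$.
\end{proof}

\begin{proposition}
\label{prop:period}
For $0 < X \leq \sqrt{q}$, we have that
\[\left(\int_{\Lambda} |I(X,\lambda)|^2 \, d\lambda\right)^{1/2} \ll q^{\e} \min\left\{X^{n/2},\ q_1^{n/2} + q_2^{n/4}\right\}.\]
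\end{proposition}

\begin{proof}
We have $|\langle E_{\lambda},M_v \phi\rangle| \leq \|M_v^{\ast} E_{\lambda}\| \, \|\phi\|$. So, by the Cauchy--Schwarz inequality and the third bound of Lemma \ref{lem:RS}, any measurable $\XX' \subset \XX$ contributes to $I(X,\lambda)$ at most
\begin{equation}
\label{eqn:trivial}
\ll q^{\e} \Bigg(\int_{\XX'} \|\phi(g)\|^2 \sum_{v \neq 0} \Omega\left(\frac{vg}{X}\right) dg\Bigg)^{1/2}.
\end{equation}
Taking $\XX' = \XX$ gives the bound $q^{\e} X^{n/2}$. We may thus assume that $X \geq q_1$, and we put $Y = X/q_1$.

Take $\XX' = \XX \setminus \XX_Y$. On this set, \eqref{eqn:count} and the inequality $X \geq Y$ give
\[\sum_{v} \Omega\left(\frac{vg}{X}\right) \ll X^n \Bigg(\sum_{v \neq 0} \Omega(Yvg) + \sum_{w \neq 0} \Omega(Ywg^{\iota})\Bigg),\]
since the bracket is $\gg 1$. By Lemma \ref{lem:RS} with $R = 1/Y$, the quantity \eqref{eqn:trivial} is $O(q^{\e} q_1^{n/2})$.

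For the remaining set $\XX_Y$, we use Bessel's inequality for Eisenstein series \cite[Section VI.2]{MW95}. It states that for a unit vector $f \in V$ and a bounded compactly supported function $F$ on $\R_{>0} G(\Q) \backslash G(\A)$,
\[\int_{\Lambda} |\langle F,E_{f,\lambda}\rangle|^2 \, d\lambda \ll \|F\|_2^2,\]
with a constant independent of $q$. We apply this to the coordinates of $1_{\XX_Y} F_X$ in an orthonormal basis of $V$. By the Cauchy--Schwarz inequality over this basis,
\[\int_{\Lambda} \left|\int_{\XX_Y} \langle E_{\lambda},F_X\rangle \, dg\right|^2 d\lambda \ll \frac{\dim V}{D} \int_{\XX_Y} \|F_X\|^2 \, dg.\]
Proposition \ref{prop:differencing} completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:twists} and \ref{thm:level}}

\begin{proof}[Proof of Theorem \ref{thm:level}]
The product of $L$-functions in $\ZZ(s,\lambda)$ has conductor $q^{n^2} = D^2 q^n$. Its functional equation and that of $\Psi_{\infty}$ give
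\[|S(X,\lambda)| = |\wt{S}(q/X,-w_0\lambda)|.\]
Here $w_0\lambda$ is $\lambda$ in reverse order, and $\wt{S}$ is formed from $\wt{\Pi}$, $\wt{\pi}'$, the dual archimedean data, and the conjugate additive character. As $\wt{\Pi}$ is again of type $q$, Lemma \ref{lem:unfold} and Proposition \ref{prop:period} apply to both $S$ and $\wt{S}$. We write
\[\ZZ\left(\frac{1}{2} + iu,\lambda\right) = n \int_0^{\infty} S(X,\lambda) (DX^n)^{-iu} \, \frac{dX}{X}\]
and split the integral at $X = \sqrt{q}$. By Minkowski's inequality, for every $u \in \R$,
\begin{equation}
\label{eqn:mean}
\left(\int_{\Lambda} \mu(\lambda)^2 \left|\ZZ\left(\frac{1}{2} + iu,\lambda\right)\right|^2 d\lambda\right)^{1/2} \ll q^{\frac{n(n - 1)}{4} + \e} \left(q_1^{1/2} + q_2^{1/4}\right)^n.
\end{equation}

It remains to pass to a single value. Put $\LL(s) \coloneqq L(s,\Pi \times \pi') q^{\e(s - 1/2 - it)^2}$, and let $A$ be the maximum of $|\LL(1/2 + iu)|$ over $u \in \R$, attained at $u_0$. It suffices to bound $A$. In the strip $-2 \leq \Re(s) \leq 3$, the $L$-function is bounded by a fixed power of $q(1 + |s|)$. So $\LL(s) \ll q^{O(1)}$ there, and $A \ll 1$ unless $u_0$ lies in a compact interval independent of $q$. We may assume that it does, and that $A \geq 1$.

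The three lines theorem, applied on each side of the critical line, gives $\LL(s) \ll A$ for $|\Re(s) - 1/2| \leq 1/\log q$. By Cauchy's estimate for $\LL'$, there is a constant $c > 0$ such that
\[\left|L\left(\frac{1}{2} + iu,\Pi \times \pi'\right)\right| \geq \frac{A}{2} \qquad \text{for } |u - u_0| \leq \frac{c}{\log q}.\]

The quotient of $\Psi_{\infty}(s,\lambda)$ by the archimedean $L$-factor is entire in $s$ and continuous in $(s,\lambda)$, and at any given point it is nonzero for some choice of data \cite{Jac09,CPS04}. The $L$-factor has no zeroes. By compactness, after decreasing $c$, one of finitely many choices of data satisfies $|\Psi_{\infty}(1/2 + iu_0,\lambda)| \gg 1$ whenever all $|\lambda_j| \leq c/\log q$. On restricting to these $\lambda$, we see that the left-hand side of \eqref{eqn:mean} at $u = u_0$ is $\gg A^r (\log q)^{-O(1)}$. The theorem follows, since $n = mr$.
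\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twists}]
We may assume that $q > 1$. Then $\Pi = \pi \otimes \chi$ is of type $q$, and $\Pi_{\infty}$ is either $\pi_{\infty}$ or its twist by the sign character. So (2) follows from Theorem \ref{thm:level}, and (1) is the case in which $\pi'$ is the trivial representation of $\GL_1$.
\end{proof}

\end{document}
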